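\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate,fullpage}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\dem}{\mathsf{dem}}
\newcommand{\vcon}{\mathsf{vcon}}
\newcommand{\econ}{\mathsf{econ}}
\newcommand{\cut}{\mathsf{cut}}
\newcommand{\sep}{\mathsf{sep}}
\newcommand{\cost}{\mathsf{cost}}
\newcommand{\len}{\mathsf{len}}
\newcommand{\pr}{\mathbb{P}}
\newcommand{\1}{\mathbf{1}}

\begin{document}

\title{{\bf Oblivious routing and flow/cut gaps for vertex congestion}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
R\"acke's theorem gives every $n$-vertex graph an oblivious routing whose edge congestion is within a factor $O(\log n)$ of optimal. When congestion is measured at the vertices, the best possible factor can be $\Omega(\sqrt n)$. We show that large subdivided cliques are the only obstruction: a graph with no subdivision of $K_h$ has an oblivious routing that is $h^{O(1)}\log n$-competitive for vertex congestion. The dependence on $n$ is optimal, already for planar graphs.

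We also prove an approximate multi-commodity Menger theorem for every family of graphs excluding a minor: for arbitrary demands, vertex cuts determine the optimal vertex congestion up to a constant factor. This establishes the analog of the Gupta--Newman--Rabinovich--Sinclair conjecture for unit vertex capacities. Both results come from a spanning subgraph that approximately preserves all flows and vertex cuts, and that has bounded degree once its bridges are removed.
\end{abstract}

\setcounter{tocdepth}{2} {\small \tableofcontents}

\section{Introduction}

An oblivious routing fixes the routes in a network before the traffic is known. R\"acke discovered that this costs very little when the scarce resource is the edges. We begin with his theorem.

Let $G=(V,E)$ be a connected graph on $n$ vertices. A {\em demand} is a non-negative function $\dem$ on the unordered pairs of distinct vertices. A {\em routing} of $\dem$ puts non-negative weights on the paths of $G$ so that the $s$-$t$ paths have total weight $\dem(s,t)$ for every pair. The {\em load} of an edge is the total weight of the paths containing it, and the {\em edge congestion} is the largest load. We write $\econ_G(\dem)$ for the least edge congestion of a routing of $\dem$.

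An {\em oblivious routing} consists of a probability distribution on $s$-$t$ paths for each pair $\{s,t\}$. Multiplying these distributions by the numbers $\dem(s,t)$ gives a routing of any demand. It is {\em $\alpha$-competitive for edge congestion} if the resulting congestion is always at most $\alpha\cdot\econ_G(\dem)$.

\begin{theorem}[\cite{Rac08}]\label{thm:racke}
Every connected $n$-vertex graph has an oblivious routing, computable in polynomial time, that is $O(\log n)$-competitive for edge congestion.
\end{theorem}

\medskip
\noindent
{\bf Vertex congestion.}
The load of a vertex is the total weight of the paths that contain it, possibly as an endpoint. This defines {\em vertex congestion}, its optimum $\vcon_G(\dem)$, and the corresponding notion of competitiveness.

Theorem \ref{thm:racke} fails badly in this setting. A construction of Azar, Cohen, Fiat, Kaplan, and R\"acke \cite{ACFKR04} leads to a lower bound of $\Omega(\sqrt n)$. Hajiaghayi, Kleinberg, R\"acke, and Leighton \cite{HKRL07} gave upper bounds of $O(\sqrt k\log n)$ for $k$ commodities and $O(\Delta\,\mathrm{polylog}\,n)$ for maximum degree $\Delta$. With Theorem \ref{thm:racke}, the latter becomes $O(\Delta\log n)$. These bounds leave open whether a polylogarithmic ratio is possible even in planar graphs, and we know of no later work that decides this. Our first theorem replaces the maximum degree by the order of the largest subdivided clique.

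\begin{theorem}[Oblivious routing for vertex congestion]\label{thm:obl}
Every connected $n$-vertex graph with no subdivision of $K_h$ has an oblivious routing, computable in polynomial time, that is $h^{O(1)}\log n$-competitive for vertex congestion.
\end{theorem}

In particular, the ratio is $O(\log n)$ for planar graphs and for every proper minor-closed family. Section \ref{sec:lower} shows that the theorem is sharp in three respects. The factor $\log n$ is needed for planar graphs, and a factor polynomial in $h$ is needed in general. Moreover, if the vertices may have arbitrary unequal capacities, the ratio can be $\Omega(\sqrt n)$ even in outerplanar graphs.

\subsection{Flows and vertex cuts}

Our second theorem describes the optimum $\vcon_G(\dem)$ itself. For $W\subseteq V$, let $\sep_G(W)$ be the total demand of the pairs $\{s,t\}$ for which every $s$-$t$ path meets $W$. Put
$$
\cut_G(\dem)=\max_{\emptyset\neq W\subseteq V}\frac{\sep_G(W)}{|W|}\,.
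$$
Then $\cut_G(\dem)\leq\vcon_G(\dem)$, with equality for a single pair by Menger's theorem. The largest ratio between the two sides, over all demands, is the {\em vertex flow/cut gap} of $G$.

For edge capacities, Gupta, Newman, Rabinovich, and Sinclair \cite{GNRS04} conjectured that the corresponding gap is bounded on every family that excludes a minor. Recent preprints \cite{Ope26a,Ope26b} prove this for planar graphs, graphs of bounded treewidth, and almost-embeddable graphs. They leave open the passage through clique-sums.

For vertex capacities, Feige, Hajiaghayi, and Lee \cite{FHL08} proved a bound of $O(\log k)$ for $k$ commodities, and a constant bound for product demands in graphs excluding a minor. Lee, Mendel, and Moharrami \cite{LMM15} obtained a constant for planar graphs with all terminals on one face, and Krauthgamer, Lee, and Rika \cite{KLR19} obtained $O(\gamma)$ for $\gamma$ faces. For unit capacities, we remove all restrictions on the demands and allow any excluded minor.

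\begin{theorem}[Multi-commodity Menger theorem]\label{thm:gap}
For every $h$ there is a constant $C_h$ such that every connected graph $G$ with no $K_h$ minor and every demand $\dem$ satisfy
$$
\vcon_G(\dem)\leq C_h\cdot\cut_G(\dem)\,.
$$
\end{theorem}

The proof uses one result from \cite{Ope26a}, stated below as Theorem \ref{thm:almost}. Theorem \ref{thm:obl} does not depend on it. We do not prove Theorem \ref{thm:gap} for arbitrary vertex capacities, a statement that would imply the full conjecture of \cite{GNRS04}. For unit capacities, the two theorems give a complete classification.

\begin{corollary}\label{cor:classes}
Let $\mathcal F$ be a family of graphs closed under topological minors.
\begin{enumerate}[(i)]
\item Its connected members have oblivious routings with polylogarithmic competitive ratio for vertex congestion if and only if $\mathcal F$ is not the family of all graphs.
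\item Its connected members have bounded vertex flow/cut gap if and only if $\mathcal F$ excludes a minor.
\end{enumerate}
\end{corollary}

\subsection{Skeletons}

When degrees are bounded, vertex and edge congestion agree up to a constant factor. One would therefore like to move all flows into a subgraph of bounded degree. A star shows that this is impossible. However, the edges of a star are bridges, and a path has no choice about which bridges it crosses. The next definition exempts bridges from the degree bound.

A connected spanning subgraph $H$ of $G$ is a {\em $(\Delta,K)$-skeleton} of $G$ if it has two properties.
\begin{enumerate}
\item[(S1)] Each vertex is incident to at most $\Delta$ edges of $H$ that are not bridges of $H$.
\item[(S2)] There are {\em regions} $U_v\subseteq V$, one for each $v\in V$, such that $v\in U_v$, the graph $H[U_v]$ is connected, $U_u\cap U_v\neq\emptyset$ whenever $uv\in E$, and each vertex lies in at most $K$ regions.
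\end{enumerate}
A region simulates many edges at $v$ at once, so a flow is charged only for its load at $v$. The star-shaped tree embeddings of \cite{LMM15} likewise treat the edges at a vertex together and tolerate unbounded tree-like branching.

The components that remain after deleting the bridges of $H$ are its {\em cells}. We say that a connected graph has {\em edge gap at most $\alpha$} if $\econ(\dem)\leq\alpha$ whenever the demand across each cut is at most the number of edges in that cut. Section \ref{sec:reduction} proves the following.

\begin{theorem}[Reduction theorem]\label{thm:reduction}
Let $H$ be a $(\Delta,K)$-skeleton of $G$.
\begin{enumerate}[(i)]
\item Given oblivious routings of the cells that are $\alpha$-competitive for edge congestion, one can compute an oblivious routing of $G$ that is $K(\alpha\Delta+1)$-competitive for vertex congestion.
\item If every cell has edge gap at most $\alpha$, then the vertex flow/cut gap of $G$ is at most $K(\alpha\Delta+1)$.
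\end{enumerate}
\end{theorem}

\subsection{The skeleton theorem}

Our main structural result is that skeletons exist, with polynomial parameters. Its proof is elementary and uses no graph structure theorem.

\begin{theorem}\label{thm:skeleton}
Every connected graph with no subdivision of $K_h$ has a $(\Delta,K)$-skeleton with $\Delta=O(h^7)$ and $K=O(h^{13})$. It can be found in polynomial time.
\end{theorem}

For Theorem \ref{thm:gap} we must also bound the edge gap of the cells.

\begin{theorem}\label{thm:edge}
For all $h$ and $\Delta$ there is a constant $\alpha(h,\Delta)$ such that every connected graph with no $K_h$ minor and maximum degree at most $\Delta$ has edge gap at most $\alpha(h,\Delta)$.
\end{theorem}

\begin{proof}[Proof of Theorems \ref{thm:obl} and \ref{thm:gap}]
Take the skeleton from Theorem \ref{thm:skeleton}. Applying Theorem \ref{thm:racke} to its cells, and then Theorem \ref{thm:reduction}(i), gives the competitive ratio $O(h^{20}\log n)$.

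If $G$ has no $K_h$ minor, then it has no subdivision of $K_h$, so the skeleton again exists. Its cells have no $K_h$ minor and have maximum degree at most $\Delta$. Theorems \ref{thm:edge} and \ref{thm:reduction}(ii) now give Theorem \ref{thm:gap}.
\end{proof}

The remaining work has three steps.

\medskip
\noindent
{\bf First step: Cores.}
A spanning tree can be forced to have large degree only by a set whose removal leaves many components. Without a subdivided clique, some of these components have few neighbors, and those neighbors are well connected without them. We detach such components until the remaining {\em core} has a spanning tree of bounded degree. Then we recurse on the detached parts.

\medskip
\noindent
{\bf Second step: Regions inside a core.}
We walk around the tree of a core and record the label $v$ at neighbors of $v$. The occurrences of each label can be split into boundedly many runs, and the labels can be given boundedly many colors, so that runs of one color do not cross. The region of $v$ follows the walk along each of its runs. When it meets a nested run of the same color, it jumps over that run by passing through the vertex that labels it. This needs only two extra edges per run, and each color contributes bounded overlap. These two steps prove Theorem \ref{thm:skeleton} in Section \ref{sec:skeleton}.

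\medskip
\noindent
{\bf Third step: Clique-sums.}
Theorem \ref{thm:edge} asks for an $L_1$ embedding that controls only the total length of the edges. In Section \ref{sec:edge} we divide a tree-decomposition into zones, which can be joined by bridges at constant total cost. Within a zone, deleting boundedly many shortest paths reduces the size of the adhesion sets, and induction applies.

\subsection{Preliminaries}

Graphs are finite and simple unless stated otherwise. A set of vertices is {\em connected} if it is non-empty and induces a connected subgraph. We identify components with their vertex sets. For $S\subseteq V$, let $N(S)$ be the set of vertices outside $S$ with a neighbor in $S$, and let $\delta(S)$ be the set of edges with exactly one end in $S$.

In a tree-decomposition, an {\em adhesion set} is the intersection of two adjacent bags. The {\em adhesion} is the largest size of such a set, or $0$ if there is only one bag. The {\em torso} of a bag is the graph it induces after every adhesion set has been made a clique.

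A {\em nesting} of a connected graph $G$ is a rooted tree of connected sets, called {\em pieces}, built as follows. The root is $V$. Each piece $C$ is given a non-empty {\em core} $Q(C)\subseteq C$, and its children are the components of $G[C\setminus Q(C)]$. We will use these immediate facts.
\begin{itemize}
\item The cores partition $V$. Two pieces are either nested, or disjoint with no edge between them.
\item If $C'$ is a child of $C$, then $N(C')\subseteq Q(C)\cup N(C)$ and $N(C')\cap Q(C)\neq\emptyset$. Hence each vertex of $N(C)$ lies in the core of a proper ancestor of $C$.
\item The bags $Q(C)\cup N(C)$ form a tree-decomposition whose adhesion sets are the sets $N(C)$ with $C\neq V$.
\end{itemize}

\section{From edge congestion to vertex congestion}
\label{sec:reduction}

Here we prove Theorem \ref{thm:reduction}. We first compare $G$ with its skeleton $H$, and then compare $H$ with its cells.

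\begin{lemma}\label{lem:transfer}
Every demand satisfies $\vcon_H(\dem)\leq K\,\vcon_G(\dem)$ and $\cut_H(\dem)\leq K\,\cut_G(\dem)$.
\end{lemma}

\begin{proof}
For a path $P$ of $G$, the set $\bigcup_{v\in P}U_v$ is connected in $H$. It therefore contains a path $P'$ of $H$ with the same ends as $P$. Replace each path $P$ of a routing by $P'$. The new load at a vertex $y$ is at most the sum of the old loads at those $v$ with $y\in U_v$. This gives the first inequality.

For $W\subseteq V$, let $W'=\{v:U_v\cap W\neq\emptyset\}$, so that $|W'|\leq K|W|$. If $P$ avoids $W'$, then $P'$ avoids $W$. Thus $\sep_H(W)\leq\sep_G(W')\leq K|W|\,\cut_G(\dem)$.
\end{proof}

Contracting the cells of $H$ gives a tree. Hence for each cell $B$ and vertex $s$, all paths of $H$ from $s$ to $B$ first meet $B$ at the same vertex $\pi_B(s)$. Define a demand $\dem_B$ on $B$ by moving the demand of each pair $\{s,t\}$ to $\{\pi_B(s),\pi_B(t)\}$, and discarding it if these two vertices coincide.

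If $\pi_B(s)\neq\pi_B(t)$, every $s$-$t$ path in $H$ meets $B$ in a $\pi_B(s)$-$\pi_B(t)$ path. Conversely, a choice of such a path in each of these cells extends, by bridges, to a unique $s$-$t$ path. So routings of the demands $\dem_B$ can be {\em concatenated} into a routing of $\dem$, in which each pair uses the path distribution of its image in each cell. Oblivious routings can be concatenated in the same way.

\begin{lemma}\label{lem:concat}
If each $\dem_B$ is routed with edge congestion at most $\lambda$, then the concatenation has vertex congestion at most $\Delta\lambda+\cut_H(\dem)$.
\end{lemma}

\begin{proof}
Let $x$ lie in the cell $B$. By (S1), the paths that use an edge of $B$ at $x$ have total weight at most $\Delta\lambda$. Any other $s$-$t$ path through $x$ meets $B$ only in $x$. In that case $B$ lies on the path of cells from $s$ to $t$, and $\pi_B(s)=\pi_B(t)=x$. So every $s$-$t$ path of $H$ contains $x$. Such pairs have total demand at most $\sep_H(\{x\})\leq\cut_H(\dem)$.
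\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:reduction}]
For (i), concatenate the oblivious routings of the cells. Restricting paths to a cell shows that $\econ_B(\dem_B)\leq\vcon_H(\dem)$. By Lemma \ref{lem:concat}, the vertex congestion is at most $(\alpha\Delta+1)\,\vcon_H(\dem)$. Now apply Lemma \ref{lem:transfer}.

For (ii), consider a cut of a cell $B$ consisting of $m$ edges, and form $W$ by choosing one end of each. If this cut separates $\pi_B(s)$ from $\pi_B(t)$, then every $s$-$t$ path of $H$ meets $W$. So the amount of $\dem_B$ across the cut is at most $m\cdot\cut_H(\dem)$. It follows that $\econ_B(\dem_B)\leq\alpha\,\cut_H(\dem)$. The two lemmas give a routing with vertex congestion at most $K(\alpha\Delta+1)\,\cut_G(\dem)$.
\end{proof}

\section{Skeletons of graphs without a subdivided clique}
\label{sec:skeleton}

Throughout this section, $h\geq3$ and $G=(V,E)$ is a connected graph with no subdivision of $K_h$. Section \ref{sec:count} isolates the consequence of this hypothesis that we need. We construct a nesting in Section \ref{sec:cores}, build regions within one core in Section \ref{sec:regions}, and assemble the skeleton in Section \ref{sec:assemble}.

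\subsection{A counting lemma}
\label{sec:count}

We use two classical theorems.

\begin{theorem}[\cite{BT98,KS96}]\label{thm:density}
There is a positive integer $\kappa=O(h^2)$ such that every $m$-vertex graph with no subdivision of $K_h$ has at most $\kappa m$ edges.
\end{theorem}

\begin{theorem}[\cite{Win89,FR94}]\label{thm:win}
Given a connected graph and an integer $t\geq1$, one can find in polynomial time either a spanning tree of maximum degree at most $t+3$, or a non-empty vertex set $W$ whose removal leaves more than $t|W|$ components.
\end{theorem}

The next lemma adds multiplicities to a counting argument that is standard in kernelization; see \cite{KLP16}.

\begin{lemma}\label{lem:count}
Let $A\subseteq V$, let $t\geq1$ be an integer, and let $\mathcal D$ be a family of disjoint connected subsets of $V\setminus A$. There is a subfamily $\mathcal D_0$ with $|\mathcal D_0|\leq t\kappa|A|$ such that for every $D\in\mathcal D\setminus\mathcal D_0$:
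\begin{enumerate}[(i)]
\item $|N(D)\cap A|<h$;
\item for any distinct $u,v\in N(D)\cap A$, at least $t$ members of $\mathcal D_0$ are adjacent to both $u$ and $v$.
\end{enumerate}
\end{lemma}

\begin{proof}
Process the members of $\mathcal D$ in turn. Assign $D$ to a pair of distinct vertices of $N(D)\cap A$ that has so far received fewer than $t$ members, if such a pair exists. Let $\mathcal D_0$ consist of the assigned members.

The pairs that receive a member form a graph $\Gamma$ on $A$, and $G$ contains a subdivision of $\Gamma$. Hence $\Gamma$ has at most $\kappa|A|$ edges and contains no $K_h$. In particular, $|\mathcal D_0|\leq t\kappa|A|$. If $D$ is unassigned, then every pair in $N(D)\cap A$ has received $t$ members. This is (ii). It also makes $N(D)\cap A$ a clique of $\Gamma$, which gives (i).
\end{proof}

\subsection{Cores with spanning trees of bounded degree}
\label{sec:cores}

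Set $b=\kappa h^2+4$.

\begin{lemma}\label{lem:core}
Let $C$ be connected with $|N(C)|<h$, and let $r\in C$. There is a set $Q$ with $r\in Q\subseteq C$ such that $G[Q]$ has a spanning tree of maximum degree at most $b$, and every component $C'$ of $G[C\setminus Q]$ has $|N(C')|<h$.
\end{lemma}

\begin{proof}
Say that distinct $x,y\in Q$ are {\em linked in $Q$} if they lie in one component of $G[Q\setminus Z]$ for every $Z\subseteq Q\setminus\{x,y\}$ with $|Z|<h$. Call a connected set $Q$ with $r\in Q\subseteq C$ {\em admissible} if, for every component $C'$ of $G[C\setminus Q]$, we have $|N(C')|<h$ and the vertices of $N(C')\cap Q$ are pairwise linked in $Q$. The set $C$ itself is admissible.

Given an admissible $Q$, apply Theorem \ref{thm:win} to $G[Q]$ with $t=\kappa h^2+1$. If it returns a tree, we are done. Otherwise we have a non-empty $W\subseteq Q$ such that the family $\mathcal D$ of components of $G[Q\setminus W]$ has more than $(\kappa h^2+1)|W|$ members. It suffices to find a smaller admissible set in this case.

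Call $D\in\mathcal D$ {\em narrow} if $|N(D)\cap W|<h$. For narrow $D$, let $D^+$ be the union of $D$ and the components of $G[C\setminus Q]$ adjacent to it. For all other $D$, let $D^+=D$. Suppose a component $C'$ of $G[C\setminus Q]$ is adjacent to a narrow $D$. In $G[Q]$, the set $N(D)\cap W$ separates $D$ from all remaining vertices. Admissibility therefore gives
$$
N(C')\cap Q\subseteq D\cup(N(D)\cap W)\,.
$$
Consequently the sets $D^+$ are disjoint and connected, and $N(D^+)\cap W=N(D)\cap W$. For narrow $D$ we also have $N(D^+)\subseteq A$, where $A=W\cup N(C)$.

Apply Lemma \ref{lem:count} to $A$ and the sets $D^+$, with $t=h$. Since $|A|\leq h|W|$, the exceptional subfamily has at most $\kappa h^2|W|$ members. At least two sets $D^+$ are not exceptional, so we may choose one with $r\notin D$. By part (i) of the lemma, $D$ is narrow and $|N(D^+)|<h$. By part (ii),
\begin{equation}\label{eq:detour}
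\text{any two vertices of $N(D)\cap W$ are both adjacent to each of $h$ members of $\mathcal D\setminus\{D\}$.}
\end{equation}

Put $Q'=Q\setminus D$. Let $Z\subseteq Q'$ with $|Z|<h$, and consider a path in $G[Q\setminus Z]$ with both ends in $Q'$. By \eqref{eq:detour}, each of its passages through $D$ can be replaced by a passage through another member of $\mathcal D$ that avoids $Z$. Thus $Q'$ is connected, and two vertices of $Q'$ that are linked in $Q$ remain linked in $Q'$.

The components of $G[C\setminus Q']$ are $D^+$ and the old components not adjacent to $D$. We have just checked the conditions for the old components. For $D^+$, the vertices of $N(D^+)\cap Q'=N(D)\cap W$ are pairwise linked in $Q'$ by \eqref{eq:detour}. Hence $Q'$ is admissible.
\end{proof}

\medskip
\noindent
{\bf The nesting.}
We build a nesting in which every piece $C$ has $|N(C)|<h$ and a distinguished vertex $r(C)\in Q(C)$. Start with $C=V$ and any vertex $r(V)$. Given $C$ and $r(C)$, Lemma \ref{lem:core} supplies the core $Q=Q(C)$ and a spanning tree $T_Q$ of $G[Q]$.

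To choose the distinguished vertices of the children, form a graph $J$ from $G[Q]$ by making $N(C')\cap Q$ a clique for every child $C'$. For $A\subseteq Q$, apply Lemma \ref{lem:count} to the children with $t=1$. It shows that at most $\kappa|A|$ children account for all the added edges within $A$. So $J[A]$ has at most
$$
\kappa|A|\left(1+\binom{h-1}{2}\right)\leq\frac{b|A|}{2}
$$
edges. By repeatedly removing a vertex of minimum degree, we order $Q$ so that each vertex has at most $b$ later neighbors in $J$. The {\em anchor} $a(C')$ of a child $C'$ is the first vertex of $N(C')\cap Q$. Let $r(C')$ be any neighbor of $a(C')$ in $C'$, and continue recursively.

For $x\in Q$, let $\widehat x$ be the union of $\{x\}$ and the children anchored at $x$. These sets are disjoint and connected. Define the set of {\em labels} of $x$ by
$$
\Lambda(x)=\{v\in Q\cap N(\widehat x): v\text{ is later than }x\}\,.
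$$
Each label of $x$ is a later neighbor of $x$ in $J$, so $|\Lambda(x)|\leq b$. By the choice of anchors, every child $C'$ satisfies
\begin{equation}\label{eq:anchor}
N(C')\cap Q\subseteq\{a(C')\}\cup\Lambda(a(C'))\,.
\end{equation}

\subsection{Regions within a core}
\label{sec:regions}

Fix a core $Q$, and set
$$
s=5b(\kappa+1)h=O(h^7),\qquad M=4bsh+s+1=O(h^{12})\,.
$$

\begin{lemma}\label{lem:regions}
There are a set $\Pi_Q$ of pairs $(x,v)$ with $v\in\Lambda(x)$, and sets $R_v\subseteq Q$ for $v\in Q$, with the following properties. Let $F$ be the multigraph obtained from $T_Q$ by adding an edge $xv$ for each $(x,v)\in\Pi_Q$.
\begin{enumerate}[(i)]
\item $F$ has maximum degree at most $2b+2s$.
\item $R_v$ is connected in $F$. It contains $v$ and every $x$ with $v\in\Lambda(x)$.
\item Each vertex lies in at most $M$ of the sets $R_v$.
\end{enumerate}
\end{lemma}

\begin{proof}
A depth-first traversal gives a walk in $T_Q$ that visits each vertex at least once and at most $b$ times. Immediately after the first visit to $x$, insert one more copy of $x$ for each $v\in\Lambda(x)$, and give that position the label $v$. We obtain a sequence $x_1,\ldots,x_\ell$ whose consecutive entries are equal or adjacent in $T_Q$. Each position has at most one label, and each vertex occupies at most $2b$ positions.

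\begin{claim}\label{claim:intervals}
For every non-empty $A\subseteq Q$, the positions can be partitioned into at most $5b(\kappa+1)|A|$ intervals, each containing fewer than $h$ distinct labels from $A$.
\end{claim}

\begin{proof}
Call a subtree $S$ of $T_Q$ {\em rich} if it avoids $A$ and its vertices together have at least $h$ distinct labels in $A$. Then $\bigcup_{x\in S}\widehat x$ is a connected subset of $V\setminus A$ with at least $h$ neighbors in $A$. By Lemma \ref{lem:count} with $t=1$, a family of disjoint rich subtrees has at most $\kappa|A|$ members.

It follows that at most $\kappa|A|$ vertices meet all rich subtrees. Indeed, root the tree, take a rich subtree whose top vertex is as deep as possible, select that vertex, discard all subtrees containing it, and repeat. The subtrees taken are disjoint.

Add $A$ to the selected vertices, obtaining a set $X$ with $|X|\leq(\kappa+1)|A|$. Make each position occupied by a vertex of $X$ a singleton interval. Each maximal interval of the remaining positions traces a subtree that avoids $X$, and this subtree is not rich. There are at most $4b|X|+1\leq5b(\kappa+1)|A|$ intervals in all.
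\end{proof}

\noindent
{\bf Runs.}
Start with $A=Q$. By averaging, some $v\in A$ occurs as a label in at most $s$ of the intervals of Claim \ref{claim:intervals}. Within each of those intervals, call the set of positions labeled $v$ a {\em run} of $v$. Remove $v$ from $A$, apply the claim to the new set, and continue until $A$ is empty. Labels removed later are said to have {\em higher rank}.

The {\em span} of a run is the interval from its first position to its last. Each label has at most $s$ runs. Their spans are disjoint, and each span contains fewer than $h$ distinct labels of higher rank.

Let $\Pi_Q$ consist of the pairs $(x_p,v)$ for which $p$ is the first or last position of a run of $v$. A vertex is the first entry of at most $b$ pairs and the second entry of at most $2s$. This proves (i).

\medskip
\noindent
{\bf Colors.}
Color the labels greedily in order of decreasing rank, so that $v$ differs in color from every higher-ranked label occurring in the span of a run of $v$. This uses at most $sh$ colors. A run has the color of its label.

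Suppose $w$ and $v$ have the same color and $w$ has lower rank. The span of a run of $w$ contains no position labeled $v$. Hence, for each run $\rho$ of $v$, this span is either disjoint from the span of $\rho$ or lies strictly between two consecutive positions of $\rho$. The runs of one color therefore form a forest under inclusion of spans, and the span of a child contains no position of its parent run.

\medskip
\noindent
{\bf Regions.}
For a run $\rho$, obtain $I(\rho)$ from its span by deleting the interior positions of the spans of its children. The endpoints of those spans are kept, and $\rho\subseteq I(\rho)$. Define
$$
R(\rho)=\{x_p:p\in I(\rho)\}\cup\{\text{labels of the children of }\rho\}\,.
$$
This set is connected in $F$. To see this, follow the sequence along the span of $\rho$. On reaching the span $[p,q]$ of a child with label $w$, pass from $x_p$ to $w$ to $x_q$ using $\Pi_Q$.

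Let $R_v$ be the union of $\{v\}$ and the sets $R(\rho)$ over all runs $\rho$ of $v$. If $p$ is the first position of such a run, then $vx_p$ is an edge of $F$. Every position labeled $v$ belongs to a run of $v$, so (ii) holds.

In each color, a position $p$ belongs to $I(\rho)$ for at most two runs: the run with the smallest span containing $p$, and its parent. A vertex $y$ occupies at most $2b$ positions, so it enters at most $2b\cdot2\cdot sh$ sets $R(\rho)$ through its positions. It enters at most $s$ more as the label of a child. Counting $R_y$ as well gives (iii).
\end{proof}

\subsection{Assembling the skeleton}
\label{sec:assemble}

The trees $T_Q$, together with the edges $a(C)r(C)$ for $C\neq V$, form a spanning tree $T$ of $G$. Root it at $r(V)$. The only edge of $T$ leaving a piece $C\neq V$ is $a(C)r(C)$. Thus every piece $C$ consists of $r(C)$ and its descendants in $T$.

For each core $Q$ and each $(x,v)\in\Pi_Q$, choose an edge $e(x,v)$ of $G$ from $v$ to a vertex $z\in\widehat x$. The {\em spoke} $P(x,v)$ is the path formed by this edge and the path of $T$ from $z$ up to $x$. Define $H$ to be $T$ together with all the edges $e(x,v)$.

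A spoke may descend through many levels of the nesting. The next lemma shows that spokes from different levels do not accumulate.

\begin{lemma}\label{lem:spokes}
Each vertex is an interior vertex of fewer than $h$ spokes.
\end{lemma}

\begin{proof}
Let $y\in Q(C_0)$ be interior to $P(x,v)$, where $x,v\in Q(C)$ and $e(x,v)=vz$. Then $y$ lies in a child $C'$ of $C$ anchored at $x$, and $C_0\subseteq C'$. The vertex $z$ is $y$ or a descendant of $y$ in $T$, so $z\in C_0$. Since $v\notin C'$, we get $v\in N(C_0)$. There are fewer than $h$ such vertices $v$. Each of them determines $C$, and then $C_0$ determines $C'$ and $x=a(C')$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:skeleton}]
We first check (S1). An edge of $H$ that is not a bridge lies on a fundamental cycle with respect to $T$. For $(x,v)\in\Pi_Q$ with $e(x,v)\notin T$, that cycle is contained in $P(x,v)\cup T_Q$. So every non-bridge belongs to a tree $T_Q$ or to a spoke.

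At a vertex $y$, the tree of its core and the spokes ending at $y$ contribute at most $2b+2s$ edges, by Lemma \ref{lem:regions}(i). The other spokes contribute at most $2h$, by Lemma \ref{lem:spokes}. Hence (S1) holds with $\Delta=2b+2s+2h=O(h^7)$.

For (S2), let $v$ lie in the core $Q=Q(C)$. Define $U_v$ as the union of
\begin{enumerate}[(a)]
\item the set $R_v$;
\item the spokes $P(x,w)$ with $(x,w)\in\Pi_Q$ and $x,w\in R_v$;
\item the cores $Q(C')$ of all pieces $C'$ with $v\in N(C')$.
\end{enumerate}

\noindent
{\em Connectivity.} Parts (a) and (b) together are connected in $H$ by Lemma \ref{lem:regions}(ii). A piece $C'$ in (c) is a proper descendant of $C$. Its core is connected in $H$ and is joined to $a(C')$ by an edge of $T$. If $C'$ is a child of $C$, then $a(C')\in R_v$ by \eqref{eq:anchor} and Lemma \ref{lem:regions}(ii). Otherwise the parent $C''$ of $C'$ also has $v\in N(C'')$, and $a(C')\in Q(C'')$. Induction on the depth of $C'$ shows that $H[U_v]$ is connected.

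\smallskip
\noindent
{\em Edges.} Let $uv\in E$. If $u$ and $v$ lie in the same core, we may assume $v$ is later. Then $v\in\Lambda(u)$, so $u\in R_v$. Otherwise we may assume $u\in Q(C')$ and $v\in N(C')$ for some piece $C'$. In both cases $u\in U_u\cap U_v$.

\smallskip
\noindent
{\em Overlap.} A vertex $y\in Q(C_0)$ belongs to (a) for at most $M$ vertices $v$. It belongs to (c) for $|N(C_0)|<h$ vertices $v$. It is interior to fewer than $h$ spokes, and each spoke occurs in (b) for at most $M$ vertices $v$. Hence (S2) holds with $K=M+h+hM=O(h^{13})$.

Finally, there are at most $n$ pieces, and the proof of Lemma \ref{lem:core} shrinks each core at most $n$ times. Every other step is greedy, so the construction takes polynomial time.
\end{proof}

\section{The edge gap of minor-free graphs of bounded degree}
\label{sec:edge}

We turn to Theorem \ref{thm:edge}. Section \ref{sec:cost} restates it as an embedding problem and records the results we use. Section \ref{sec:delete} shows that shortest paths can be deleted cheaply, and Section \ref{sec:adhesion} carries out the induction on adhesion.

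\subsection{Embeddings of small total length}
\label{sec:cost}

Let $Y$ be a graph with positive edge lengths $\len$. Write $d_Y$ for its shortest-path distance and $\len(Y)$ for its total edge length. Define
$$
\cost(Y)=\min_f\sum_{uv\in E(Y)}\|f(u)-f(v)\|_1\,,
$$
where $f:V(Y)\to L_1$ ranges over maps with $\|f(x)-f(y)\|_1\geq d_Y(x,y)$ for all $x,y$ in a common component. The $L_1$ pseudometrics on a finite set are the non-negative combinations of cuts, so this is a linear program and the minimum is attained. The cost is additive over components.

The following is the usual duality between flows and embeddings \cite{LLR95}.

\begin{lemma}\label{lem:dual}
If $Y$ is connected and $\cost(Y)\leq\alpha\,\len(Y)$ for all positive lengths, then $Y$ has edge gap at most $\alpha$.
\end{lemma}

\begin{proof}
Suppose the demand across each cut is at most the number of its edges. Writing an optimal $f$ as a combination of cuts gives
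$$
\sum_{\{x,y\}}\dem(x,y)\,d_Y(x,y)\leq\sum_{\{x,y\}}\dem(x,y)\,\|f(x)-f(y)\|_1\leq\cost(Y)\leq\alpha\,\len(Y)\,.
$$
By linear programming duality, $\econ_Y(\dem)$ is the supremum of the left side over all positive lengths with $\len(Y)=1$.
\end{proof}

A graph is {\em $k$-almost-embeddable} if, after deleting at most $k$ vertices, it has the form $G_0\cup G_1\cup\cdots\cup G_k$ with the following properties. The graph $G_0$ is drawn on a surface of Euler genus at most $k$ with $k$ disjoint open discs removed. The graphs $G_1,\ldots,G_k$ are disjoint and possibly empty. Each $G_i$ meets $G_0$ in the vertices $u_1,\ldots,u_m$ lying, in this order, on the boundary of the $i$th disc. Finally, $G_i$ has a path-decomposition $(X_1,\ldots,X_m)$ of width at most $k$ with $u_j\in X_j$ for all $j$.

\begin{theorem}[\cite{RS03}]\label{thm:rs}
For every $h$ there is a $k$ such that every graph with no $K_h$ minor has a tree-decomposition of adhesion at most $k$ whose torsos are $k$-almost-embeddable.
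\end{theorem}

\begin{theorem}[\cite{Ope26a}]\label{thm:almost}
For every $k$ there is a constant $c_k$ such that every connected $k$-almost-embeddable graph, with arbitrary positive edge lengths, embeds into $L_1$ with distortion at most $c_k$.
\end{theorem}

Theorem \ref{thm:almost} is derived in \cite{Ope26a} from the planar embedding theorem of that paper, the bounded-treewidth theorem of \cite{Ope26b}, and a reduction of Lee and Sidiropoulos \cite{LS09}.

Call a graph {\em $c$-good} if each of its connected subgraphs, with arbitrary positive lengths, embeds into $L_1$ with distortion at most $c$. A $k$-almost-embeddable graph is $c_{k+1}$-good: add a universal vertex, and make all edges outside the given subgraph very long.

\subsection{Deleting a shortest path}
\label{sec:delete}

Removing shortest paths is a known method for constructing embeddings; see the peeling lemma of \cite{LS09} and the decompositions of \cite{AFGN22}. We need a version for total length. Its proof uses the standard truncation of an $L_1$ metric by random parities.

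\begin{lemma}\label{lem:delete}
If $P$ is a shortest path in $Y$, then $\cost(Y)\leq1280\,\bigl(\cost(Y-V(P))+\len(Y)\bigr)$.
\end{lemma}

\begin{proof}
We may assume that $Y$ is connected. Let $g$ be optimal for $Y-V(P)$, and put $\mu(x,y)=\|g(x)-g(y)\|_1$. After translating the images of the components far apart, we have $\mu(x,y)\geq d_Y(x,y)$ for all $x,y\notin P$. Write $\mu(x,y)=\sum_Sm_S|\1_S(x)-\1_S(y)|$ with $m_S\geq0$.

For each $r\in\{2^i:i\in\mathbb Z\}$, take independent Poisson variables $n_S$ with means $m_S/r$. For $x\notin P$, set $\xi_r(x)=(-1)^{\sum_{S\ni x}n_S}$. Then $\pr[\xi_r(x)\neq\xi_r(y)]=\frac12(1-e^{-2\mu(x,y)/r})$, and so
\begin{equation}\label{eq:parity}
\frac14\min\left\{1,\frac{\mu(x,y)}{r}\right\}\leq\pr[\xi_r(x)\neq\xi_r(y)]\leq\frac{\mu(x,y)}{r}\,.
\end{equation}
For $x\in P$, set $\xi_r(x)=1$. We view these random signs as elements of $L_1$.

Let $p_0$ be an end of $P$, let $a(x)=d_Y(x,P)$, and let $\varphi_r(x)=\max\{0,\,r/2-|a(x)-r|\}$. Each $\varphi_r$ is $1$-Lipschitz, is at most $r/2$, and vanishes on $P$. At each vertex, at most two of these functions are non-zero. Define
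$$
f(x)=d_Y(x,p_0)\oplus\bigoplus_r\varphi_r(x)\,\xi_r(x)\,.
$$

Let $uv$ be an edge. The first coordinate changes by at most $\len(uv)$, and $\sum_r|\varphi_r(u)-\varphi_r(v)|\leq4\,\len(uv)$. If $u$ or $v$ is on $P$, this gives $\|f(u)-f(v)\|_1\leq5\,\len(uv)$. Otherwise, by \eqref{eq:parity}, the signs add at most $\sum_r2\varphi_r(u)\mu(u,v)/r\leq2\mu(u,v)$. The sum over all edges is thus at most $5\,\len(Y)+2\,\cost(Y-V(P))$.

It remains to show that $\|f(x)-f(y)\|_1\geq t/256$, where $t=d_Y(x,y)$. Assume $a(x)\geq a(y)$. Comparing $x$ and $y$ with their nearest points on the shortest path $P$ gives
$$
|d_Y(x,p_0)-d_Y(y,p_0)|\geq t-2a(x)-2a(y)\,.
$$
This is at least $t/2$ when $a(x)\leq t/8$.

Otherwise choose $r$ with $2r/3\leq a(x)<4r/3$. Then $\varphi_r(x)\geq r/6$ and $r\geq3t/32$. If $y\in P$, the block $r$ contributes at least $r/6\geq t/64$. If $y\notin P$, then \eqref{eq:parity} shows that it contributes at least
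$$
\varphi_r(x)\cdot\pr[\xi_r(x)\neq\xi_r(y)]\geq\frac{\min\{r,t\}}{24}\geq\frac{t}{256}\,.
$$
The map $256f$ proves the lemma.
\end{proof}

\subsection{Reducing the adhesion}
\label{sec:adhesion}

Fix $c\geq1$. Let $\mathcal G(j,\Delta)$ be the family of graphs of maximum degree at most $\Delta$ that have a tree-decomposition of adhesion at most $j$ with $c$-good torsos. We begin with a standard normalization.

\begin{lemma}\label{lem:normal}
Every connected $Y\in\mathcal G(j,\Delta)$ has a nesting whose associated tree-decomposition has adhesion at most $j$ and $c$-good torsos.
\end{lemma}

\begin{proof}
Root the given decomposition $(X_t)$. Let $V_t$ be the set of vertices that occur only in bags of the subtree at $t$. The set $V_t\setminus X_t$ is the disjoint union of the sets $V_{t'}$ over the children $t'$ of $t$, and no edge joins two of these sets. Moreover, $N(V_{t'})\subseteq X_t\cap X_{t'}$.

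For a piece $C$, let $t=t(C)$ be the lowest node with $C\subseteq V_t$, and set $Q(C)=C\cap X_t$. This is non-empty because $C$ is connected. We maintain that $C$ is a component of $Y[V_{t(C)}]$, which holds for the root piece. A child $C'$ of $C$ is then a component of $Y[V_{t'}]$ for a child $t'$ of $t$, and hence also of $Y[V_{t(C')}]$.

It follows that $N(C)$ and every $N(C')$ are empty or lie in adhesion sets at $t$. So they have size at most $j$, and the torso at $C$ is a subgraph of the torso at $t$.
\end{proof}

Connecting adhesion sets by paths of low congestion is an idea of Boja\'nczyk and Pilipczuk \cite{BP16}. Geniet and Giocanti \cite{GG26} applied it to cycle bases of minor-free graphs. Below we connect only some of the adhesion sets, using shortest paths. Deleting those paths then shrinks the other adhesion sets.

\begin{lemma}\label{lem:induct}
For all $j\geq0$ and $\Delta\geq1$ there is a constant $\beta(j,\Delta)$, depending also on $c$, such that every $Y\in\mathcal G(j,\Delta)$ with positive lengths has $\cost(Y)\leq\beta(j,\Delta)\,\len(Y)$.
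\end{lemma}

\begin{proof}
We use induction on $j$, for all $\Delta$ at once, and may assume that $Y$ is connected. If $j=0$, then $Y$ lies in a single bag and we take $\beta=c$.

Let $j\geq1$ and $m=j\Delta$. Take the nesting from Lemma \ref{lem:normal}, and call the ends in $C$ of the edges of $\delta(C)$ the {\em ports} of the piece $C$. Every piece has $|\delta(C)|\leq m$.

\medskip
\noindent
{\bf Zones.}
We designate some pieces $L$ as {\em leaders}, from the top down, and give each a set $A_L\subseteq L$. The root is a leader, with $A_L=\emptyset$. For any other leader $L$, choose a port $p_L$. Let $S_L$ be a tree formed by shortest paths in $Y[L]$ from $p_L$ to all ports of $L$, and let $A_L=V(S_L)$.

The {\em successors} of a leader $L$ are the maximal pieces properly contained in $L$ and disjoint from $A_L$. They become leaders in turn. The {\em zone} $Z_L$ is $L$ minus its successors. The zones partition $V(Y)$, and $A_L\subseteq Z_L$.

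A successor $L'$ of $L$ contains no port of $L$ and is not adjacent to another successor. Thus every edge of $\delta(L')$ joins a vertex of $A_{L'}\subseteq Z_{L'}$ to a vertex of $Z_L$. It follows that each edge of $Y$ either lies within one zone or belongs to $\delta(L')$ for exactly one leader $L'$.

For a non-root leader $L$, put $\sigma(L)=\len(\delta(L))+\len(S_L)$. The edge sets counted here are disjoint for different leaders, so
\begin{equation}\label{eq:sigma}
\sum_L\sigma(L)\leq\len(Y)\,.
\end{equation}
Any two vertices of $N(L)$ are joined through $L$ by a path of length at most $\sigma(L)$.

Form a graph $Y_L$ from $Y[Z_L]$ as follows. For each successor $L'$, join every two vertices of $N(L')$ by an edge of length $\sigma(L')$. Among parallel edges, keep a shortest one. The graph $Y_L$ is connected and has maximum degree at most $m$. Its distances are at least those of $Y[L]$. By \eqref{eq:sigma},
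\begin{equation}\label{eq:total}
\sum_L\len(Y_L)\leq\left(1+\binom j2\right)\len(Y)\leq j^2\,\len(Y)\,.
\end{equation}

\begin{claim}\label{claim:drop}
For every leader $L$, we have $Y_L-A_L\in\mathcal G(j-1,m)$.
\end{claim}

\begin{proof}
The piece $L$ and its descendants that meet $A_L$ form a subtree of the nesting. Their cores partition $Z_L$, and every successor of $L$ is a child of one of them. Restrict their bags to $Z_L\setminus A_L$.

Each added edge of $Y_L$ lies in an old adhesion set $N(L')$, and hence in the bag of the parent of $L'$. Adding an edge inside an adhesion set changes no torso. We therefore obtain a tree-decomposition of $Y_L-A_L$ whose torsos are subgraphs of old torsos.

Its adhesion sets are the sets $N(C)\cap(Z_L\setminus A_L)$, where $C\subsetneq L$ meets $A_L$. If $N(C)\not\subseteq L$, then a vertex of $N(C)$ has been removed. Otherwise $C$ contains no port of $L$. The tree $S_L$ then contains both a vertex of $C$ and the vertex $p_L\notin C$, so it meets $N(C)$. Again a vertex of $N(C)$ has been removed.
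\end{proof}

For a non-root leader, the tree $S_L$, rooted at $p_L$, can be partitioned into at most $m$ vertex-disjoint descending paths. Each is a shortest path in $Y[L]$, hence in $Y_L$, and remains so when the others are deleted. Apply Lemma \ref{lem:delete} to these paths in turn. Claim \ref{claim:drop} and the induction hypothesis then give, for every leader,
\begin{equation}\label{eq:zone}
\cost(Y_L)\leq\gamma\,\len(Y_L),\qquad\text{where }\gamma=1280^m\bigl(\beta(j-1,m)+m\bigr)\,.
\end{equation}

\medskip
\noindent
{\bf Joining the zones.}
Let $Y^*$ be the union of the graphs $Y_L$ and one edge $e_L\in\delta(L)$ for each non-root leader $L$. It is connected, the edges $e_L$ are bridges, and $d_{Y^*}\geq d_Y$.

Extend an optimal embedding of each $Y_L$ to $Y^*$ by making it constant beyond each incident edge $e_{L'}$. Take the direct sum of these maps. For each $e_L$, add the indicator of one side of that bridge, multiplied by its length. The resulting map $f$ does not contract $d_{Y^*}$. By \eqref{eq:total} and \eqref{eq:zone},
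$$
\sum_{uv\in E(Y^*)}\|f(u)-f(v)\|_1\leq(\gamma j^2+1)\,\len(Y)\,.
$$

Finally, we route the edges of $Y$ in $Y^*$. An edge within a zone is routed on itself. For $uv\in\delta(L)$ with $v\in L$, write $e_L=u_0v_0$ with $v_0\in L$. Use the edge $uu_0$ if $u\neq u_0$, then $e_L$, and then the path of $S_L$ from $v_0$ to $v$.

An edge of $Y^*$ is used at most once for itself. It is used at most $2\Delta$ times in the role of $uu_0$, since the routed edge shares an end with it. It is used at most $m$ times in the other two roles. The triangle inequality now yields
$$
\cost(Y)\leq(1+2\Delta+m)(\gamma j^2+1)\,\len(Y)\,,
$$
which completes the induction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:edge}]
By Theorems \ref{thm:rs} and \ref{thm:almost}, the graph belongs to $\mathcal G(k,\Delta)$, where $k$ depends only on $h$ and $c=c_{k+1}$. Apply Lemmas \ref{lem:induct} and \ref{lem:dual}.
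\end{proof}

\section{Lower bounds}
\label{sec:lower}

We finish by checking the sharpness claims from the introduction. The second and third examples are variants of the known obstructions in \cite{ACFKR04,HKRL07}, adapted to our conventions.

\medskip
\noindent
{\bf The factor $\log n$.}
On the $n$-vertex square grid, every oblivious routing has ratio $\Omega(\log n)$ for edge congestion \cite{BL99,MMVW97}. The vertex and edge congestion of a routing in the grid differ by a factor of at most $4$. So the same lower bound holds for vertex congestion.

\medskip
\noindent
{\bf The dependence on $h$.}
Take the complete graph on $\mathbb Z_q$ and subdivide each edge $ij$ by a vertex $m_{ij}$. For $q\geq3$, this graph has no subdivision of $K_{q+1}$. Fix an oblivious routing. Let $p(i,j)$ be the probability that the route from $m_{ij}$ to a uniformly random element of $\mathbb Z_q$ contains $i$. Since $p(i,j)+p(j,i)\geq1$, some $i$ has $\sum_{j\neq i}p(i,j)\geq(q-1)/2$.

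For $t\in\mathbb Z_q$, put a unit demand between $m_{ij}$ and $j+t$ for every $j\neq i$. By averaging over $t$, one of these demands gives $i$ a load of at least $(q-1)/2$. On the other hand, each of them can be routed with vertex congestion at most $3$, using paths inside the walks $m_{ij},\,j,\,m_{j,j+t},\,j+t$ (stopping at $j$ if $t=0$). The competitive ratio is therefore at least $(q-1)/6=\Omega(\sqrt n)$.

\medskip
\noindent
{\bf Unequal capacities.}
Suppose the congestion at a vertex is its load divided by its capacity. Take $q^2$ four-cycles $z\,s_i\,y_i\,t_i$ that share only the vertex $z$. This graph is outerplanar. Give each $y_i$ capacity $1$ and every other vertex capacity $q$.

A unit demand on all pairs $\{s_i,t_i\}$ can be routed with congestion $1$, and so can a demand of $q$ on any single pair. If an oblivious routing sends at least half of every pair through $z$, the first demand has congestion at least $q/2$ at $z$. Otherwise a demand of the second kind has congestion at least $q/2$ at some $y_i$. The ratio is again $\Omega(\sqrt n)$.

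\begin{proof}[Proof of Corollary \ref{cor:classes}]
If $\mathcal F$ omits a graph on $h$ vertices, then no member contains a subdivision of $K_h$, and Theorem \ref{thm:obl} applies. The subdivided cliques above give the converse in (i).

One direction of (ii) is Theorem \ref{thm:gap}. Conversely, suppose every graph is a minor of a member of $\mathcal F$. A cubic minor is also a topological minor, so $\mathcal F$ contains every cubic graph. Cubic expanders with uniform demands have flow/cut gap $\Omega(\log n)$ \cite{LR99}. Since their degree is bounded, this holds for vertices as well as for edges.
\end{proof}

\end{document}
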